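# Second-order sharp interface limit of a multi-phase transitions model: the line tension of triple junctions

Claude

*Autonomous unpublished manuscript*

**Abstract.** The second-order Γ-limit of a mass constrained vectorial Modica–Mortola functional with several wells is computed on the flat torus, in every dimension. Besides a surface term and a bulk term, it contains a line tension: an energy proportional to the measure of the codimension two set where three phases meet. No symmetry of the potential, no nondegeneracy of the heteroclinic connections, and no regularity or stability of the limiting partition are assumed. The proof rests on a randomized rounding of diffuse minimizers and on a regularity theory for triple junctions that is uniform in the width of the interface.

## 1. Introduction

When three phases of a material coexist, they meet along lines. Gibbs observed that these lines should carry an energy of their own, the *line tension*, and physicists compute it from van der Waals-type models (see [RW, Chapter 8]). This energy is invisible in the sharp interface limit, which records only the areas of the interfaces. It has to be sought in the next term of the expansion.

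This paper identifies that term for the mass constrained functionals
$$
\int_\Omega\Big[\frac1\varepsilon W(u)+\varepsilon|\nabla u|^2+f(x)\cdot u\Big]dx ,
$$
where $u$ is vector-valued and $W$ has several wells. The field $f$, which may be zero, models a temperature that differs from the coexistence temperature by $O(\varepsilon)$.

### 1.1. Previous works

The first-order limit was found by Modica [Mod] and Sternberg [Ste] in the scalar case, by Fonseca and Tartar [FT] for two wells in $\mathbb R^M$, and by Baldo [Bal] for several wells (see also [Amb]). Cristoferi and Gravina [CG] treated wells that depend on the position, and their hypotheses were weakened in [CDP].

Higher-order expansions by Γ-convergence were introduced by Anzellotti and Baldo [AB]. For a scalar phase variable with a mass constraint, the second-order limit was computed by Dal Maso, Fonseca and Leoni [DFL] for a class of symmetric potentials, and by Leoni and Murray [LM] in general. These works use rearrangements, which have no counterpart for three phases. The line tension of [ABS] has a different origin, namely a potential on the boundary of the container.

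For three or more wells, the quantitative results concern mainly the plane, where they were developed to construct junction solutions: see Alikakos and Geng [AG], Sandier and Sternberg [SS], and Alikakos, Fusco and Geng [AFG]. Their lower bounds lose a fractional power of $\varepsilon$. For instance, the error in [AFG] lies between $-C\varepsilon^{1/3}$ and $C\varepsilon$. To the best of our knowledge, no second-order Γ-limit is known in the presence of triple junctions, even in two dimensions.

### 1.2. Statement of the main results

Let $\Omega:=\mathbb R^N/\mathbb Z^N$ with $N\ge2$, and let $f\in C^2(\Omega;\mathbb R^M)$. Let $d_W$ be the geodesic distance with conformal factor $2\sqrt W$, and set $\sigma_{ij}:=d_W(z_i,z_j)$. We assume the following.

- **(H.1)** $W\in C^2(\mathbb R^M;[0,\infty))$ vanishes exactly on a set $Z=\{z_1,\dots,z_k\}$ of $k=M+1$ affinely independent points, and each $D^2W(z_i)$ is positive definite.
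- **(H.2)** There are $R_0,c>0$ such that $\nabla W(z)\cdot z\ge c|z|$ for $|z|\ge R_0$.
- **(H.3)** There are affinely independent points $P_1,\dots,P_k\in\mathbb R^M$ with $|P_i-P_j|=\sigma_{ij}$.
- **(H.4)** The minimizer $q_{ij}$ of $\int_{\mathbb R}(|q'|^2+W(q))$ among curves from $z_i$ to $z_j$ is unique up to translations.

By (H.3) the triangle inequalities are strict, so $q_{ij}$ exists and has energy $\sigma_{ij}$ (see [ZS]). We normalize it by $\int s|q_{ij}'(s)|^2ds=0$ and set
$$
\ell_{ij}:=\int_{-\infty}^0(q_{ij}-z_i)\,ds+\int_0^\infty(q_{ij}-z_j)\,ds .
$$

A *partition* is a map $v\in BV_{loc}(\mathbb R^N;Z)$, and $\Sigma_{ij}$ denotes its interface between the phases $i$ and $j$. We set
$$
\mu_u:=\Big(\varepsilon|\nabla u|^2+\frac{W(u)}\varepsilon\Big)dx\quad(\varepsilon>0),\qquad 
\mu_v:=\sum_{i<j}\sigma_{ij}\mathcal H^{N-1}\llcorner\Sigma_{ij}\quad(\varepsilon=0).
$$

**Definition 1.1.** Fix $\mathcal M$ in the interior of the convex hull of $Z$. For $\varepsilon\ge0$ let $E_\varepsilon(u):=\mu_u(\Omega)$. Let $\mathcal F_\varepsilon(u):=E_\varepsilon(u)+\int_\Omega f\cdot u$ if $\int_\Omega u=\mathcal M$ and $u\in H^1$ (respectively, $u$ is a partition), and $\mathcal F_\varepsilon(u):=\infty$ otherwise. Set $\mathfrak m:=\min\mathcal F_0$.

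Let $J$ be a set of three indices. Let $\triangle\subset\mathbb R^2$ be a triangle with vertices $p_h$, $h\in J$, side lengths $|p_i-p_j|=\sigma_{ij}$, and incentre $0$. Put $Y(y):=z_h$ where $p_h\cdot y$ is largest. This is the triple junction that obeys Young's law. Orient the sides $a=1,2,3$ cyclically. If the side $a$ runs from $p_i$ to $p_j$, write $\sigma_a:=\sigma_{ij}$, $q_a:=q_{ij}$ and $\nu_a:=(p_j-p_i)/\sigma_a$. Let $n_a$ be its outer normal and $\mathcal C_a$ the cone over it.

**Definition 1.2.** A bounded $U\in H^1_{loc}(\mathbb R^2;\mathbb R^M)$ is a *junction profile* if, for some shifts $h_a\in\mathbb R$, the difference $U(y)-q_a(\nu_a\cdot y-h_a)$ and its gradient decay exponentially in each $\mathcal C_a$. The *line tension* is $\tau_J:=\inf\mathcal E(U)$, the infimum over all junction profiles of
$$
\mathcal E(U):=\lim_{R\to\infty}\Big[\int_{B_R}\big(|\nabla U|^2+W(U)\big)dy-R\sum_a\sigma_a\Big].
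$$

For a partition $u$, let $T$ be the closed set of points having no neighborhood in which $u$ takes at most two values. Let $T_J\subset T$ be the set of points at which some blow-up is congruent to $Y\times\mathbb R^{N-2}$, with phases $J$. If $u$ minimizes $\mathcal F_0$, let $\lambda\in\mathbb R^M$ be its Lagrange multiplier (see Lemma 5.1), and write $\lambda_f:=\lambda-f$.

**Theorem 1.3.** *Assume* (H.1)–(H.4).

*(i) Let $u$ minimize $\mathcal F_0$. Then the sets $T_J$ are disjoint $C^1$ manifolds of dimension $N-2$ and finite measure, and the rest of $T$ has dimension at most $N-3$. Moreover, $\tau_J$ is finite whenever $T_J\neq\emptyset$.*

*(ii) As $\varepsilon\to0$, the functionals $(\mathcal F_\varepsilon-\mathfrak m)/\varepsilon$ Γ-converge in $L^1$ to a functional $\mathcal F^{(2)}$. It equals $\infty$ unless $u$ minimizes $\mathcal F_0$, in which case*
$$
\boxed{\ \mathcal F^{(2)}(u)=\sum_J\tau_J\,\mathcal H^{N-2}(T_J)-\sum_{i<j}\int_{\Sigma_{ij}}\lambda_f\cdot\ell_{ij}\,d\mathcal H^{N-1}-\frac12\int_\Omega\lambda_f\cdot D^2W(u)^{-1}\lambda_f\,dx .\ }
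$$

Since the functionals are equi-coercive, we obtain a selection criterion among minimal partitions.

**Corollary 1.4.** *We have $\min\mathcal F_\varepsilon=\mathfrak m+\varepsilon\min\mathcal F^{(2)}+o(\varepsilon)$, and every cluster point of minimizers of $\mathcal F_\varepsilon$ minimizes $\mathcal F^{(2)}$.*

### 1.3. Sketch of the strategy

The limiting partition may be degenerate and may have singularities of unknown type. For this reason we do not expand around it. Instead, we convert a diffuse competitor into a partition and follow the change of energy up to $o(\varepsilon)$.

As in the selection principle of [CL], we may assume that the competitor is an almost minimizer. Where it has only two phases, a random level set of $d_W(z_i,u)$ yields a partition at no expected cost. Random thresholds are used in a similar way for multiway cuts in [CKR]. The cost of gluing these pieces is governed by the size of the set where three phases meet.

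To bound this size we prove an excess decay estimate near triple junctions. The excess is measured against the paired calibrations of Lawlor and Morgan [LMo], in the spirit of [FHLS], and the method is De Giorgi's harmonic approximation. For sharp interfaces with equal tensions such regularity is due to Taylor [Tay], Simon [Sim], and Colombo, Edelen and Spolaor [CES]; for unequal tensions see White [W1]. Here we need it uniformly in $\varepsilon$ and with the optimal error $\varepsilon/r$. Lower strata are handled by an induction on scales modeled on Hardt and Simon [HS].

Finally, in boxes of size $K\varepsilon$ along the junction, the diffuse energy contains the line tension by slicing, while the partition can be straightened near the junction.

### 1.4. A discussion on the assumptions

Assumption (H.3) is void for two wells, and for three wells it is the strict triangle inequality. For any number of wells it holds if the tensions are equal or nearly equal. It ensures that exactly three phases meet in codimension two.

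Assumption (H.4) is also made in [SS]. Without it an interface may carry line defects between different connections (see [ABG]), and these would enter at the same order.

We work on the torus, so contact with a container is not treated. The wells of $W+\varepsilon f\cdot u$ move with $x$ only by $O(\varepsilon)$, so the wells of [CG], which move by $O(1)$, are not covered.

### 1.5. Outline of the paper

Section 2 collects preliminaries. Section 3 constructs the random partition, and Section 4 contains the regularity theory. Theorem 1.3 is proved in Section 5.

## 2. Preliminaries

Constants $C,c$ depend only on $N$ and $W$ unless stated otherwise. For a set $J$ of indices let $Z_J:=\{z_i:i\in J\}$. Fix $\delta_0>0$ such that $W$ is uniformly convex on each ball $B_{4\delta_0}(z_l)$, and $q_{ij}$ misses this ball if $l\ne i,j$. Recall that $|q_{ij}'|^2=W(q_{ij})$, that $q_{ij}$ converges exponentially to the wells, and that $d_W(z_i,q_{ij}(s))=\int_{-\infty}^s2|q_{ij}'|^2$.

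### 2.1. The first-order limit

We use the following form of the results in [Bal, Amb], on bounded Lipschitz open sets $A$.

- Uniformly bounded maps $u_\varepsilon$ with bounded energies subconverge in $L^1$ to a partition $v$, and $\liminf\int_A2\sqrt{W(u_\varepsilon)}|\nabla u_\varepsilon|\ge\mu_v(A)$.
- Every partition has a uniformly bounded recovery sequence.
- The same holds for any continuous potential comparable to $W$, with its own tensions.

**Lemma 2.1.** *(i) If curves $q_n$ from $z_i$ to $z_j$ have energies tending to $\sigma_{ij}$, then, after translations, $q_n-q_{ij}\to0$ in $H^1(\mathbb R)$.*

*(ii) Let $u_\varepsilon$ be uniformly bounded, with $u_\varepsilon\to v$ in $L^1_{loc}$ and $\mu_{u_\varepsilon}\rightharpoonup\mu_v$. If $g$ is continuous and vanishes near $Z$, then*
$$
\frac{g(u_\varepsilon)}\varepsilon dx\rightharpoonup\sum_{i<j}\Big(\int_{\mathbb R}g(q_{ij})\Big)\mathcal H^{N-1}\llcorner\Sigma_{ij},\qquad 
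g(u_\varepsilon)\mu_{u_\varepsilon}\rightharpoonup\sum_{i<j}\Big(\int_{\mathbb R}2g(q_{ij})|q_{ij}'|^2\Big)\mathcal H^{N-1}\llcorner\Sigma_{ij}.
$$

*Proof.* (i) Translate so that $d_W(z_i,q_n(0))=\sigma_{ij}/2$. By the strict triangle inequalities, $q_n$ stays away from the other wells, from $z_j$ on $(-\infty,0]$, and from $z_i$ on $[0,\infty)$. Hence $q_n-q_{ij}$ is bounded in $H^1$. Any weak limit of $q_n$ is a minimizer, and so a translate of $q_{ij}$. Convergence of the energies makes $q_n'$ and $\sqrt{W(q_n)}$ converge strongly in $L^2$, which gives (i).

(ii) We may take $g$ bounded. By (i), the tensions of $W+sg$ are at least $\sigma_{ij}+s\int g(q_{ij})-o(|s|)$. Apply the lower bound for $W+sg$ on open sets with $\mu_v$-null boundary, for both signs of $s$, and let $s\to0$. This gives the first limit. The second follows because $\varepsilon|\nabla u_\varepsilon|^2-W(u_\varepsilon)/\varepsilon\to0$ in $L^1_{loc}$, by the lower bound for $2\sqrt W|\nabla u_\varepsilon|$. ∎

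### 2.2. Almost minimizers

**Definition 2.2.** Let $\varepsilon,\Lambda\ge0$ with $\varepsilon\Lambda\le1$. A map $u$ on $\mathbb R^N$ with $|u|\le R_0$ (a partition, if $\varepsilon=0$) is an *$(\varepsilon,\Lambda)$-minimizer* if
$$\mu_u(B)\le\mu_w(B)+\Lambda\|u-w\|_{L^1}$$
whenever $B$ is a ball of radius at most $1/\Lambda$ and $\{u\ne w\}\Subset B$.

Then $u(x+r\,\cdot)$ is an $(\varepsilon/r,\Lambda r)$-minimizer. For $\varepsilon>0$, the first variation and elliptic estimates give
$$
|2\varepsilon\Delta u-\varepsilon^{-1}\nabla W(u)|\le\Lambda,\qquad|\nabla u|\le C/\varepsilon. \tag{2.1}
$$

**Lemma 2.3.** *Let $u$ be an $(\varepsilon,\Lambda)$-minimizer and let $w$ be bounded. Let $\varphi$ be a Lipschitz function with values in $[0,1]$, supported in a ball as above, with $\varepsilon\operatorname{Lip}\varphi\le1/2$. Set $A:=\{0<\varphi<1\}$. Then, with $C$ depending also on $\sup|w|$,*
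$$
\int\varphi\,d\mu_u\le\int\varphi\,d\mu_w+\Lambda\int_{\{\varphi>0\}}|u-w|+C\operatorname{Lip}\varphi\Big(\int_A|u-w|^2+\varepsilon(\mu_u+\mu_w)(A)\Big).
$$

*Proof.* Let $l:=\varepsilon\operatorname{Lip}\varphi$. Compare $u$ with $u+\min\{1,(\varphi-t)_+/l\}(w-u)$. On $\{t<\varphi<t+l\}$ the energy of this map is at most $C(\mu_u+\mu_w+\varepsilon^{-1}|u-w|^2dx)$. Now average over $t\in(0,1-l)$. If $\varepsilon=0$, cut along $\{\varphi=t\}$ and use the coarea formula. ∎

Taking $w=z_1$ and using (2.1), we get $\mu_u(B_r)\le Cr^{N-1}$ for $\Lambda r\le1/4$.

Taking recovery sequences for $w$, we get *compactness*. If $\varepsilon_n\to0$ and $\Lambda_n\to\Lambda$, then $(\varepsilon_n,\Lambda_n)$-minimizers subconverge in $L^2_{loc}$ to a $(0,\Lambda)$-minimizer, and their energy measures converge.

For $|J|\le2$, call a ball *$J$-clean* if every ball $B_s$ contained in it satisfies
$$\int_{B_s}\operatorname{dist}(u,Z_J)^2\le C_0\varepsilon s^{N-1}.$$
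The constant $C_0$ is fixed in the next lemma. For $\varepsilon=0$ this means that $u\in Z_J$ in the ball.

**Lemma 2.4.** *There are $\eta_0,L_0,C_0>0$ such that the following hold for $|J|\le2$ and $r\le r_1:=1/(L_0\Lambda)$.*

*(i) If $\int_{B_r(x)}\operatorname{dist}(u,Z_J)^2\le\eta_0r^N$, then $B_{r/8}(x)$ is $J$-clean.*

*(ii) If $\int_{B_r(x)}|u-z_i|^2\le C_1\varepsilon r^{N-1}$, then $\int_{B_{r/16}(x)}|u-z_i|^2\le C\varepsilon^{3/2}r^{N-3/2}$, with $C$ depending on $C_1$.*

*Proof.* (i) We use the infiltration lemma [Leo] (see also [W2]). It states that, under strict triangle inequalities, a $(0,0)$-minimizer whose phases outside $J$ have small volume in $B_1$ takes values in $Z_J$ in $B_{1/2}$.

By compactness, if $r\ge L_0\varepsilon$ and $L_0$ is large, the hypothesis therefore passes from $B_r(x)$ to every $B_s(y)$ with $y\in B_{r/4}(x)$ and $r/16\le s\le r/4$. Iterating, it holds for all $s\in[L_0\varepsilon/4,r/4]$. This settles the case $\varepsilon=0$.

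For $\varepsilon>0$ let $D:=\operatorname{dist}(u,Z\setminus Z_J)$. Apply Poincaré's inequality on balls of radius $L_0\varepsilon/4$ to a cutoff function of $D$, which vanishes on at least half of each such ball. For $B_s\subset B_{r/8}(x)$ with $s\ge L_0\varepsilon$ this gives
$$
|\{D<\delta_0\}\cap B_s|\le C\varepsilon\,\mu_u(\{\delta_0\le D\le2\delta_0\}\cap B_{2s}). \tag{2.2}
$$
On $\{D\ge\delta_0\}$ we have $\operatorname{dist}(u,Z_J)^2\le CW(u)$. Hence
$$
\int_{B_s}\operatorname{dist}(u,Z_J)^2\le C\varepsilon\,\mu_u(B_{2s})\le C\varepsilon s^{N-1}. \tag{2.3}
$$
For radii below $L_0\varepsilon$ the required bound is trivial if $C_0$ is large.

(ii) We may assume that $r/\varepsilon$ is large. Lemma 2.3 with $w=z_i$, together with Hölder's inequality, gives $\mu_u(B_{r/2})\le C\varepsilon^{1/2}r^{N-3/2}$. Now use (2.3) with $J=\{i\}$. ∎

### 2.3. Calibrations and minimizing partitions

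A *calibration* of type $J$, where $|J|=3$, is an affine map $p:\mathbb R^M\to\mathbb R^N$ built in three steps. First send each $z_h$ to $P_h$. Then project orthogonally onto the plane through $\{P_h\}_{h\in J}$. Finally, embed this plane isometrically in $\mathbb R^N$ with the incentre at $0$.

Put $p_h:=p(z_h)$. By (H.3), $|p_i-p_j|\le\sigma_{ij}$, with equality for $i\neq j$ only if $i,j\in J$. Let $Y_p(x):=z_h$, where $h\in J$ maximizes $p_h\cdot x$. Its *spine* is the orthogonal complement of the range of $p$. The *excess* of a partition $v$ is the measure
$$
\operatorname{Exc}_p(v):=\mu_v-\operatorname{div}p(v)\ge0 .
$$
Let $\nu$ be the normal to $\Sigma_{ij}$ pointing into phase $j$. The density of the excess on $\Sigma_{ij}$ is $\frac12\sigma_{ij}|\nu-(p_j-p_i)/\sigma_{ij}|^2$ if $i,j\in J$, and it is at least $c$ otherwise.

Suppose $\operatorname{Exc}_p(v)=0$ in a ball. Then either $v$ is constant there, or $v\in Z_J$ and $Dp(v)$ is symmetric and nonnegative. In the latter case $p(v)$ is the gradient of a maximum of affine functions. In particular $p(v)$ is monotone, and if three phases are present then $v$ is a translate of $Y_p$.

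**Lemma 2.5.** *For a $(0,\Lambda)$-minimizer, $\dim T\le N-2$ and $\dim(T\setminus\bigcup_JT_J)\le N-3$. The latter set is empty if $N=2$.*

*Proof.* By the monotonicity formula and Almgren's stratification (see [W3]), outside a set of dimension at most $N-2$ some blow-up is invariant along a hyperplane. Outside a set of dimension at most $N-3$, some blow-up is a cylinder over a planar minimizing cone. By Lemma 2.4, a point with a blow-up having at most two phases is not in $T$. So it suffices to show that a nonconstant planar minimizing cone is a half-plane or a $Y$.

Let its sectors carry the phases $i_1,\dots,i_n$ in cyclic order. Consider a sector of phase $j$ and angle $\alpha<\pi$ between the phases $i$ and $l$. Inserting a short $il$-interface at its vertex cannot decrease the energy, and therefore
$$\sigma_{ij}^2+\sigma_{jl}^2+2\sigma_{ij}\sigma_{jl}\cos\alpha\le\sigma_{il}^2 .$$
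Thus every sector angle is at least the corresponding exterior angle of the closed polygon $P_{i_1}\dots P_{i_n}$. The sector angles add up to $2\pi$. By Fenchel's theorem equality holds for each sector, and the polygon is planar and convex. By (H.3) it is a triangle or a doubled segment. ∎

## 3. Rounding a diffuse minimizer to a partition

In Sections 3 and 4, $u$ is a periodic $(\varepsilon,\Lambda)$-minimizer with $\Lambda\ge4$ and $\varepsilon\le r_1$. When $u$ is rescaled, all objects attached to it are rescaled with it. The *two-phase radius* is
$$
\rho(x):=\sup\{r\le r_1: B_r(x)\text{ is $J$-clean for some $J$ with }|J|=2\}.
$$
It is $1$-Lipschitz, and $\rho\ge\varepsilon$.

Suppose that rescalings $u_n$ with $\varepsilon_n\to0$ converge to a partition $w$, and let $r\le r_1$. If $w$ takes at most two values in $B_r(x)$, then $\rho_n(x)\ge r/8$ for large $n$, by Lemma 2.4. Conversely, if $\limsup\rho_n(x)\ge r$, then $w$ takes at most two values in $B_r(x)$.

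**Lemma 3.1.** *With $\kappa_*=3/2$, for all $x$ and all $s<r\le r_1$,*
$$
|\{\rho\le s\}\cap B_r(x)|\le Cs^{\kappa_*}r^{N-\kappa_*}. \tag{3.1}
$$

*Proof.* We may assume $s\ge\varepsilon$. We claim that there are $\theta_0,C_1>0$ with the following property. If $s\le\theta_0r$ and $\Lambda r\le\theta_0$, then $\{\rho\le s\}\cap B_r(x)$ is covered by a set of measure at most $C_1s^{\kappa_*}r^{N-\kappa_*}$ and by balls of radii $s_m\in[\theta_0r,r/2]$ with
$$\sum_m s_m^{N-\kappa_*}\le\tfrac12r^{N-\kappa_*}.$$

If not, rescale a sequence of counterexamples to $r=1$ and pass to a limiting $(0,0)$-minimizer $w$. By Lemma 2.5, the set $T\cap\overline B_1$ of $w$ is covered by open balls with $\sum s_m^{N-\kappa_*}\le1/2$. Every other point has a neighborhood that misses $\{\rho_n\le s_n\}$ for large $n$. A finite subcover of $\overline B_1$ gives a contradiction.

Fix $s$, and let $g(r)$ be the supremum over $x$ of the left-hand side of (3.1) divided by $s^{\kappa_*}r^{N-\kappa_*}$. Then $g\le C$ on $[s,s/\theta_0]$, and $g(r)\le C_1+\frac12\sup_{[\theta_0r,r/2]}g$ for larger $r\le\theta_0/\Lambda$. So $g$ is bounded there, and the remaining radii follow by covering. ∎

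We shall improve the exponent to $\kappa_*=2$ in Corollary 4.6.

Let $\varepsilon>0$. Choose a periodic Whitney cover by balls $B_\alpha:=B_{\rho_\alpha/200}(x_\alpha)$, where $\rho_\alpha:=\rho(x_\alpha)$, such that the balls $4B_\alpha$ have bounded overlap. Give each ball a *label* $J_\alpha$, with $|J_\alpha|=2$, for which $B_{\rho_\alpha}(x_\alpha)$ is $J_\alpha$-clean. Define the *bulk set*
$$\mathcal B:=\{x:\min_ld_W(z_l,u(x))\le\varepsilon^{3/2}\}.$$

**Proposition 3.2.** *There are a random periodic partition $v$ and a function $\beta\ge0$ such that*
$$
\mathbb E\mu_v\le\mu_u\llcorner\mathcal B^c+\beta\,dx,\qquad\beta\le C/\rho,\qquad\int_{B_\alpha}\beta\le C\varepsilon^{3/2}\rho_\alpha^{N-5/2}. \tag{3.2}
$$
*If (3.1) holds with $\kappa_*\in\{3/2,2\}$, and $\rho(x)\le r\le r_1$, then*
$$
\int_{B_r(x)}\beta\le C(\varepsilon/r)^{\kappa_*-1}r^{N-1},\qquad\mathbb E\int_{B_r(x)}|v-u|^2\le C\varepsilon r^{N-1}. \tag{3.3}
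$$

*Proof.* **Step 1** (*two phases*). For $J=\{i,j\}$ with $i<j$, let $\psi_J(z):=\Theta(d_W(z_i,z))$. Here $\Theta$ is nondecreasing, goes from $0$ to $1$ on $[0,\sigma_{ij}]$, is constant on each interval $[\sigma_{il}-\varepsilon^{3/2},\sigma_{il}+\varepsilon^{3/2}]$, and has slope at most $(1+C\varepsilon^{3/2})/\sigma_{ij}$. Then
$$\psi_J(z)\le C|z-z_i|^2,\qquad 1-\psi_J(z)\le C|z-z_j|^2,$$
and $\nabla[\psi_J(u)]=0$ a.e. on $\mathcal B$.

Draw a single $t$ uniformly from $(0,1)$. Let $v_J:=z_j$ on $\{\psi_J(u)>t\}$ and $v_J:=z_i$ elsewhere. By the coarea formula and Young's inequality,
$$
\mathbb E\mu_{v_J}=\sigma_{ij}|\nabla[\psi_J(u)]|\,dx\le(1+C\varepsilon^{3/2})\mu_u\llcorner\mathcal B^c .
$$

**Step 2** (*gluing*). Order the Whitney balls. Dilate each by an independent factor that is uniform in $(1,2)$. At each point let $v:=v_{J_\alpha}$, where $\alpha$ is the first dilated ball containing that point. Averaging over the dilations, the expected energy on the cuts has density at most
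$$
C\sum_{\alpha,\alpha'}\rho_\alpha^{-1}\,\mathbf 1_{2B_\alpha\cap2B_{\alpha'}}\,\mathbb P(v_{J_\alpha}\ne v_{J_{\alpha'}}).
$$
Let $\beta$ be this function plus the density of $C\varepsilon^{3/2}\mu_u$. The first two inequalities in (3.2) follow.

If $2B_\alpha$ meets $2B_{\alpha'}$, then $B_{\rho_\alpha/2}(x_\alpha)$ is clean for both labels. There are three cases.

- If the labels agree, the probability vanishes.
- If they are disjoint, cleanliness forces $\rho_\alpha\le C\varepsilon$.
- If they share exactly one index $i$, the probability is at most $C|u-z_i|^2$, and Lemma 2.4(ii) applies on $B_{\rho_\alpha/2}(x_\alpha)$.

In each case the contribution is at most $C\varepsilon^{3/2}\rho_\alpha^{N-5/2}$.

**Step 3.** Summing over the Whitney balls gives $\int_{B_r}\beta\le C\varepsilon^{3/2}\int_{B_{2r}}\rho^{-5/2}$. Since $\mathbb E|v_J-u|^2\le C\operatorname{dist}(u,Z_J)^2$, cleanliness gives $\mathbb E\int_{B_r}|v-u|^2\le C\varepsilon\int_{B_{2r}}\rho^{-1}$. Now (3.3) follows from (3.1) and $\rho\ge\varepsilon$. ∎

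**Remark 3.3.** Let rescalings $u_n$ with $\varepsilon_n\to0$ converge to a partition $w$. Near a point outside the set $T$ of $w$, the radii $\rho_n$ are bounded below. So, for large $n$, the labels near that point contain all phases of $w$ that accumulate at it.

Near a point of an $ij$-interface, all labels therefore equal $\{i,j\}$. In a small ball $B$ around an interior point of phase $i$, Lemma 2.4 gives $\mathbb E|\{v_n\ne z_i\}\cap B|=O(\varepsilon_n^{3/2})$.

For $\varepsilon=0$ we put $v:=u$ and $\beta:=0$. In both cases, the *excess of $u$* is the measure
$$
X_p:=\mu_u+\beta\,dx-\operatorname{div}p(\mathbb Ev)=\mathbb E\operatorname{Exc}_p(v)+(\mu_u+\beta\,dx-\mathbb E\mu_v). \tag{3.4}
$$
Both terms on the right are nonnegative. For $\varepsilon>0$ the map $\mathbb Ev$ is Lipschitz, so $X_p$ has a bounded density. We set $e_p(x,r):=r^{1-N}X_p(B_r(x))$.

## 4. Regularity near triple junctions

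### 4.1. Partitions with small excess

Fix a calibration $p$ of type $J$ with range $\mathbb R^2\times\{0\}$, and drop it from the notation. Write $x=(y,t)\in\mathbb R^2\times\mathbb R^{N-2}$ and $Q_s:=\{|y|<s\}\times(-s,s)^{N-2}$. The jump set $S$ of $Y$ consists of the three faces $F_a:=\{(sn_a,t):s\ge0\}$.

Let $b:S\to\mathbb R^2$ have Lipschitz constant at most a small $\kappa_0$. Extend it so that it is constant along $\nu_a$ in a narrow wedge around each $F_a$, and then to $\mathbb R^N$, with Lipschitz constant $C\kappa_0$. Set $\Xi:=\mathrm{id}+b$ and $Y^b:=Y\circ\Xi^{-1}$.

Let $\mathbf n$ be the normal to $\Xi(F_a)$ whose length is the area element. The density of $\operatorname{Exc}(Y^b)$, pulled back to $F_a$, is
$$
\sigma_a(|\mathbf n|-\mathbf n\cdot\nu_a)=\tfrac12\sigma_a|\nabla(b\cdot\nu_a)|^2\,(1+O(|\nabla b|)). \tag{4.1}
$$
Accordingly, define $\mathcal D_b:=\frac12\sum_a\sigma_a|\nabla(b\cdot\nu_a)|^2\,\mathcal H^{N-1}\llcorner F_a$.

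Let $U$ be a fixed Lipschitz junction profile with zero shifts, and let $w^b(x):=U(y(\Xi^{-1}x)/\varepsilon)$. For $\varepsilon=0$ put $w^b:=Y^b$. In the wedge around $F_a$ the Jacobian of $\Xi$ is $j:=\mathbf n\cdot\nu_a$, and the normal coordinate $\nu_a\cdot\Xi^{-1}$ has gradient $\mathbf n/j$. The profile $q_a$ therefore has energy
$$\tfrac12\sigma_a(|\mathbf n|^2/j+j)\le\sigma_a|\mathbf n|+C|\nabla b|^4$$
per unit area of $F_a$. All other contributions decay exponentially away from the spine. Hence, for a Lipschitz cutoff $\varphi$ with $\Xi^{-1}(\operatorname{supp}\varphi)\subset Q_s\subset Q_2$,
$$
\int\varphi\,d\mu_{w^b}\le\int\varphi\,d\mu_{Y^b}+C\int_{S\cap Q_s}|\nabla b|^4+C_\varphi\varepsilon,\qquad\int_{Q_2}|w^b-Y^b|^2\le C\varepsilon. \tag{4.2}
$$

Below, $H^1(S)$ denotes the maps that are $H^1$ on each face and have a common trace on the spine. Lipschitz maps are dense in it.

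**Lemma 4.1.** *Let $v_n\to Y$ in $L^1(Q_3)$ and $\delta_n\to0^+$. Suppose the measures $\delta_n^{-2}\operatorname{Exc}(v_n)$ are bounded on $Q_3$ and converge weakly to $\xi$. Along a subsequence, there are constants $c_n\to0$ and a map $b\in H^1(S\cap Q_2;\mathbb R^2)$ with the following properties.*

*(i) $\mathcal D_b\le\xi$ on $Q_2$.*

*(ii) For every Lipschitz $\tilde b$, $\ \limsup\delta_n^{-1}\|v_n-Y^{c_n+\delta_n\tilde b}\|_{L^1(Q_1)}\le C\|b-\tilde b\|_{L^2}$.*

*(iii) Let $s<2$ with $\xi(\partial Q_s)=0$, let $b_*\in H^1$ equal $b$ outside $Q_s$, and let $\gamma>0$. Then there are $s_1\in(s,s+\gamma)$, a Lipschitz cutoff $\varphi$ equal to $1$ on $Q_s$ and supported in $Q_{s_1}$, and $\kappa_0$-Lipschitz maps $b_n'\to0$, such that*
$$|\{v_n\ne Y^{b_n'}\}\cap\{0<\varphi<1\}|=o(\delta_n^2)$$
*and*
$$
\limsup\delta_n^{-2}\Big(\int\varphi\,d\operatorname{Exc}(Y^{b_n'})+\int_{S\cap Q_{s_1}}|\nabla b_n'|^4\Big)\le\mathcal D_{b_*}(Q_s)+\gamma .
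$$

*Proof.* We often omit the index $n$. For small $\omega>0$, let $\mathcal N_\omega$ be the set of $x\in Q_{5/2}$ such that $\operatorname{Exc}(v)(B_s(x))>\omega s^{N-1}$ for some $s\le1/4$. Such radii $s$ tend to zero as $n\to\infty$. Let $G_i$ be the set of density points of phase $i$ in $Q_{5/2}\setminus\mathcal N_\omega$.

**Step 1** (*density bound*). Let $i\in J$, and choose a vector $e$ with $e\cdot(p_i-p_j)\ge1$ for both other indices $j\in J$. The formula for the density of the excess gives
$$c|D\mathbf 1_{\{v=z_i\}}|\le e\cdot D\mathbf 1_{\{v=z_i\}}+C\operatorname{Exc}(v).$$
For $i\notin J$ the same holds with $e=0$.

Let $x\notin\mathcal N_\omega$, and let $m(s)$ be the volume fraction of phase $i$ in $B_s(x)$. Test the inequality with a cutoff and use the relative isoperimetric inequality. If $m(s)$ is small, this gives $m(s/2)\le C(\omega+m(s))^{N/(N-1)}$. So for small $m_0$ and $\omega$, the bound $m(s)\le m_0$ passes from $s$ to $s/2$.

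It follows that $m(s)>m_0$ for all $s\le1/4$ whenever $x\in G_i$. Since $v_n\to Y$, the set $G_i$ is empty for $i\notin J$. For $i\in J$ it converges, in the Hausdorff distance, to the $i$-th cell of $Y$.

**Step 2** (*three graphs*). Fix $\kappa\ll\kappa_0$. If $\omega$ is small and $n$ is large, then for the side $a$ from $p_i$ to $p_j$,
$$
\nu_a\cdot(x'-x)\ge-\kappa|x'-x|\qquad\text{for all }x\in G_i,\ x'\in G_j .
$$
For $|x-x'|\ge1/8$ this follows from the Hausdorff convergence. For closer points, rescale $B_{2|x-x'|}(x)$ to unit size and argue by contradiction as $\omega\to0$. The limit has zero excess, so it is monotone. By Step 1 it contains the phases $i$ and $j$ in every neighborhood of the respective limit points, and this is a contradiction.

Therefore $G_i$ and $G_j$ are separated by the graph of a $2\kappa$-Lipschitz function $g_a(s,t)$ over the hyperplane that contains $F_a$. Moreover, $g_a\to0$ uniformly on $F_a\cap Q_{9/4}$.

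For $s\ge0$, let $c(s,t)\in\mathbb R^2$ be the unique solution of
$$\nu_a\cdot c=g_a(s+n_a\cdot c,t),\qquad a=1,2,$$
and let $d(s,t):=g_3(s+n_3\cdot c,t)-\nu_3\cdot c$. Both functions are $\kappa'$-Lipschitz, with $\kappa'=C\kappa$. Let $\tilde d$ be the truncation of $d$ to $[-2\kappa's,2\kappa's]$. Define $b_n:=c$ on $F_1\cup F_2$ and $b_n:=c+\tilde d\,\nu_3$ on $F_3$.

Then $b_n$ is $C\kappa$-Lipschitz and tends to zero uniformly on $S\cap Q_{9/4}$. The faces of $Y^{b_n}$ lie on the three graphs, except in the set
$$H:=\{(y,t):|y-c(0,t)|<C_\kappa|d(0,t)|\}.$$
Thus $v=Y^{b_n}$ a.e. outside $\mathcal N_\omega\cup H$.

**Step 3** (*the exceptional set*). We claim that $H\cap Q_{9/4}\subset\mathcal N_{\omega'}$ for a small $\omega'\le\omega$.

If $d(0,t)\ne0$, the three graphs enclose a triangle in the slice $t$. Hence there is a ball of radius $c|d(0,t)|$, at distance at most $C|d(0,t)|$ from $(c(0,t),t)$, on which the three functions $\nu_a\cdot x-g_a$ have the same strict sign. This ball meets no $G_i$, so almost all of it lies in $\mathcal N_\omega$. On the other hand, for $x\notin\mathcal N_{\omega'}$, Vitali's lemma gives $|\mathcal N_\omega\cap B_s(x)|\le C(\omega'/\omega)s^N$. The claim follows.

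Choose disjoint balls $B_m$ of radii $s_m$, with $\operatorname{Exc}(v)(B_m)>\omega's_m^{N-1}$, such that the balls $5B_m$ cover $\mathcal N_{\omega'}$. Then $\sum s_m^{N-1}\le C\delta_n^2$, and so
$$
|\{v\ne Y^{b_n}\}\cap Q_{9/4}|\le\sum_m|5B_m|=o(\delta_n^2). \tag{4.3}
$$

Let $O:=\bigcup10B_m$. The finite measure $\sum s_m^{-1}\mathcal L^N\llcorner5B_m$ has zero $(N-1)$-density at $\mathcal H^{N-1}$-a.e. point outside $O$. At such points $\bigcup5B_m$ has zero Lebesgue density. Hence $\operatorname{Exc}(v)=\operatorname{Exc}(Y^{b_n})$ on $Q_{9/4}\setminus O$.

Outside $O$, the excess therefore controls $|\nabla g_a|^2$. Inside $O$, the graphs have area at most $C\sum s_m^{N-1}$. Furthermore, where $\tilde d=d$ we have $|\nabla b_n|\le C\sum_a|\nabla g_a|(s+n_a\cdot c,t)$, and where $\tilde d\ne d$ the corresponding point of the third graph lies in $H$. Thus, for every closed $A\subset\overline Q_2$ that is invariant under rotations of $y$,
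$$
\limsup\delta_n^{-2}\int_{S\cap A}|\nabla b_n|^2\le C\xi(A). \tag{4.4}
$$

**Step 4** (*conclusion*). Let $c_n$ be the mean of $b_n$ on $S\cap Q_2$. Along a subsequence, $(b_n-c_n)/\delta_n$ converges weakly in $H^1$ and strongly in $L^2$ to some $b$.

Outside a subset of $S$ of vanishing measure, $|\nabla b_n|\le\delta_n^{1/2}$ and $\Xi\notin O$. So (4.1) and weak lower semicontinuity give (i).

Statement (ii) follows from (4.3), because the $L^1$ distance of two partitions $Y^{b_1}$ and $Y^{b_2}$ is at most $C\|b_1-b_2\|_{L^1(S)}$.

For (iii), choose $s_1$ so close to $s$ that $\xi(\overline Q_{s_1}\setminus Q_s)$ is small. Let $\zeta$ be a cutoff equal to $1$ on $Q_s$, and let $\varphi$ be a cutoff equal to $1$ near $\operatorname{supp}\zeta$ and supported in $Q_{s_1}$. Then choose a Lipschitz $\tilde b$ close to $b_*$ in $H^1$, and put
$$b_n':=\zeta\,(c_n+\delta_n\tilde b)+(1-\zeta)\,b_n .$$
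On $\{0<\varphi<1\}$ use (4.3). In $Q_s$ use (4.1) and $|\nabla b_n'|=O(\delta_n)$. On $S\cap Q_{s_1}\setminus Q_s$, by (4.4),
$$\limsup\delta_n^{-2}\int|\nabla b_n'|^2\le C\xi(\overline Q_{s_1}\setminus Q_s)+C_\zeta\|\tilde b-b_*\|^2_{H^1},$$
which is as small as we wish. ∎

The first consequence is that a partition can shed the excess it carries near the spine. Define the prism
$$\Pi_{\theta,\gamma}:=\theta\triangle\times(-1+\gamma,1-\gamma)^{N-2}.$$

**Lemma 4.2.** *For every $\gamma\in(0,1)$ there are $\theta,\delta_1>0$ with the following property. Every partition $v$ with $\|v-Y\|_{L^1(Q_3)}\le\delta_1$ can be modified in a compact subset of $Q_1$ to a partition $v'$ with*
$$
\mu_{v'}(Q_1)\le\mu_v(Q_1)-\operatorname{Exc}(v)(\Pi_{\theta,\gamma})+\gamma\operatorname{Exc}(v)(Q_3).
$$

*Proof.* Compactly supported modifications change $\mu_v(Q_1)$ and $\operatorname{Exc}(v)(Q_1)$ by the same amount. Suppose the statement fails for $\theta_n\to0$ and $v_n\to Y$. Then $\delta_n^2:=\operatorname{Exc}(v_n)(Q_3)>0$.

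If $\delta_n\ge c>0$ along a subsequence, replace $v_n$ by $Y$ in a box $Q_s$, $s\in(1-\gamma,1)$, on whose boundary the mismatch tends to zero. This gives a contradiction.

If $\delta_n\to0$, apply Lemma 4.1(iii) with $b_*=b$, with $s\in(1-\gamma,1)$, and with a tolerance $\gamma'<\min\{\gamma/2,1-s\}$. Paste $Y^{b_n'}$ into $v_n$ along a level set of $\varphi$. Averaging over the level, we find $v_n'$ with
$$
\mu_{v_n'}(Q_1)-\mu_{v_n}(Q_1)\le\delta_n^2\big(\mathcal D_b(Q_s)+\gamma'+o(1)\big)-\operatorname{Exc}(v_n)(Q_s).
$$
Since $\mathcal D_b$ does not charge the spine, Lemma 4.1(i) gives
$$\mathcal D_b(Q_s)\le\liminf\delta_n^{-2}\operatorname{Exc}(v_n)(Q_s\setminus\Pi_{\theta_n,\gamma}).$$
This is again a contradiction. ∎

### 4.2. Decay of the excess

**Lemma 4.3.** *For every $\kappa>0$ there is $\delta>0$ with the following property. If $\rho(x)\le r/16$ and $e_p(x,r)+\varepsilon/r+\Lambda r\le\delta$, then*
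$$\|u(x+r\,\cdot)-Y_p(\cdot-c)\|_{L^2(B_1)}\le\kappa\quad\text{for some }|c|\le C\rho(x)/r+\kappa.$$
*Moreover, if $x'\in B_{r/2}(x)$ has distance $D$ from the spine of $Y_p(\cdot-x-rc)$, then $D/C-\kappa r\le\rho(x')\le CD+\kappa r$.*

*Proof.* Argue by compactness. By (3.3) and (3.4) the limit has zero excess. It has three phases in $B_s$ for each $s>8\lim\rho(x)/r$, so it is a translate of $Y_p$ by a vector of the stated size. The bounds on $\rho(x')$ follow from the observations at the start of Section 3. ∎

**Lemma 4.4.** *Let $\eta(x,r):=r^{1-N}\int_{B_r(x)}\beta+\varepsilon/r+\Lambda r$. There are $\theta\in(0,1/2)$ and $\delta,C>0$ with the following property. If $\rho(x)/r+e_p(x,r)+\eta(x,r)\le\delta$, then there is a calibration $p'$ of the same type such that*
$$
|p'-p|^2\le Ce_p(x,r),\qquad e_{p'}(x,\theta r)\le\theta\,e_p(x,r)+C\eta(x,r).
$$

*Proof.* The numbers $\theta$ and $\gamma$ will be fixed at the end. Suppose the statement fails with $C=n$ and $\delta=1/n$. Rotate so that $p$ is as in Section 4.1, rescale $B_r(x)$ to $B_{3N}$, and let $\delta_n^2:=X_p(B_{3N})$.

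Since the choice $p'=p$ fails, $\eta_n=o(\delta_n^2)$. By Lemma 4.3, $u_n\to Y$. Along a subsequence, $\delta_n^{-2}X_p\rightharpoonup\xi_0$, with total mass at most $1$.

**Step 1** (*a good sample*). Let $\varphi_0:=\int_1^{3/2}\mathbf 1_{Q_s}\,ds$. Choose a sample $v_n$ for which
$$
\int\varphi_0\,d\operatorname{Exc}(v_n)+\gamma\operatorname{Exc}(v_n)(Q_3)+\gamma\frac{\delta_n^2}{\varepsilon_n}\int_{Q_3}|v_n-u_n|^2
$$
does not exceed its expectation. The last term is absent if $\varepsilon_n=0$. By (3.3) and (3.4), the expectation is at most $\int\varphi_0\,dX_p+C\gamma\delta_n^2$.

So Lemma 4.1 applies to $v_n$ and gives $\xi$ and $b$. Moreover $\int_{Q_3}|v_n-u_n|^2=o(\delta_n^2)$, and
$$
\xi(Q_s)\le\xi_0(Q_s)+C\gamma\quad\text{for a set of }s\in(1,3/2)\text{ of positive measure.} \tag{4.5}
$$

**Step 2** (*comparison*). Take $s$, $b_*$, $\varphi$ and $b_n'$ as in Lemma 4.1(iii), and apply Lemma 2.3 with $w=w^{b_n'}$. On $\{0<\varphi<1\}$, the squared $L^2$ distance from $u_n$ to $w$ is $o(\delta_n^2)$. So is the $L^1$ distance from $\mathbb Ev$ to $Y^{b_n'}$, because both $v$ and $Y^{b_n'}$ take values in $Z$. With (4.2) and (3.4) we obtain
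$$
\int\varphi\,dX_p\le\int\varphi\,d\operatorname{Exc}(Y^{b_n'})+C\int_{S\cap Q_{s_1}}|\nabla b_n'|^4+o(\delta_n^2).
$$
Therefore, for all but countably many $s<2$,
$$
\xi_0(Q_s)\le\mathcal D_{b_*}(Q_s)\quad\text{whenever }b_*=b\text{ outside }Q_s. \tag{4.6}
$$

**Step 3** (*harmonic approximation*). Fix $s$ satisfying (4.5) and (4.6), and let $b_*$ minimize $\mathcal D_{b_*}(Q_s)$ among these competitors. The normal components $h_a:=b_*\cdot\nu_a$ are subject only to the constraint $\sum\sigma_ah_a=0$ on the spine. Indeed, the linear version of the construction in Step 2 of Lemma 4.1 realizes any such triple. By orthogonality, Lemma 4.1(i), (4.5) and (4.6),
$$
\mathcal D_{b-b_*}(Q_s)=\mathcal D_b(Q_s)-\mathcal D_{b_*}(Q_s)\le C\gamma .
$$

View the $h_a$ as functions on one half-space. They are harmonic, the sum $\sum\sigma_ah_a$ vanishes on the boundary, and the differences $h_a-h_{a'}$ satisfy the Neumann condition. By reflection they are smooth up to the spine, with uniform estimates.

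At the origin their derivatives along $n_a$ coincide, and their derivatives in $t$ satisfy the constraint. Hence there is an antisymmetric matrix $A$, with $|A|\le C$, such that $h_a-\nu_a\cdot Ax$ has zero gradient on $F_a$ at the origin. It follows that
$$
\mathcal D_{b-Ax}(Q_{6N\theta})\le C\theta^{N+1}+C\gamma .
$$

**Step 4** (*tilting*). Let $p':=e^{\delta_nA}p$. Let $\varphi$ be the average of $\mathbf 1_{Q_s}$ over $s\in(3N\theta,6N\theta)$. For a Lipschitz $\tilde b$ put $\tilde Y:=Y^{c_n+\delta_n\tilde b}$. Integrating by parts,
$$
\int\varphi\,d(X_{p'}-X_p)=\int\varphi\,d\big(\operatorname{Exc}_{p'}(\tilde Y)-\operatorname{Exc}_p(\tilde Y)\big)+O(\delta_n)\,\|\mathbb Ev-\tilde Y\|_{L^1(Q_1)} .
$$
The two excesses of $\tilde Y$, divided by $\delta_n^2$, converge to $\mathcal D_{\tilde b-Ax}$ and $\mathcal D_{\tilde b}$. Use Lemma 4.1(ii) and let $\tilde b\to b$ in $H^1$. Then (4.6), with $b_*=b$, gives
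$$
\limsup\delta_n^{-2}\int\varphi\,dX_{p'}\le\int\varphi\,d(\xi_0-\mathcal D_b+\mathcal D_{b-Ax})\le C\theta^{N+1}+C\gamma .
$$
With $\gamma=\theta^{N+1}$ this yields $e_{p'}(x,\theta r)\le C\theta^2e_p(x,r)$ for large $n$. For small $\theta$ this is a contradiction. ∎

**Proposition 4.5.** *For every $\kappa>0$ there are $\delta,L>0$ with the following properties. Suppose that*
$$e_p(x_0,10r_0)+\varepsilon/r_0+\Lambda r_0\le\delta,$$
*and use coordinates $(y,t)$ centred at $x_0$ and adapted to $p$. Let $x,x'\in B_{r_0}$.*

*(i) For $L\rho(x)\le r\le8r_0$ there is a calibration $p_{x,r}$ with $|p_{x,r}-p|\le\kappa$ and*
$$
e_{p_{x,r}}(x,r)\le C\delta\,(r/r_0)^{1/2}+C(\varepsilon/r)^{\kappa_*-1},
$$
*where $\kappa_*\in\{3/2,2\}$ is any exponent for which (3.1) holds.*

*(ii) $|y-y'|\le\kappa|x-x'|+L\max\{\rho(x),\rho(x')\}$.*

*(iii) If also $\|u(x_0+r_0\,\cdot)-Y_p\|_{L^2(B_1)}\le\delta$, then every slice $\{t\}$ with $|t|\le r_0/2$ contains a point with $|y|\le\kappa r_0$ and $\rho\le L\varepsilon$.*

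*Proof.* (i) By (3.3), $\eta(x,r)\le C(\varepsilon/r)^{\kappa_*-1}+\Lambda r$. Iterate Lemma 4.4 from the radius $8r_0$. The recursion gives the stated bound. Since $\varepsilon\le\rho$, this bound keeps the hypotheses of Lemma 4.4 valid as long as $r\ge L\rho(x)$. The total rotation is at most $C(\delta^{1/2}+L^{-1/4})$.

(ii) Let $r:=4|x-x'|$. If $r\ge L\max\{\rho(x),\rho(x')\}$, then (i) and Lemma 4.3 show that both points lie within $\kappa r/32$ of a translate of the spine of $p_{x,r}$. Use (i) with a smaller $\kappa$ to compare this spine with that of $p$. If $r$ is smaller, the inequality is trivial.

(iii) Let $L_1$ be a large constant for which (i) holds, and let $r_m:=2^{-m}r_0/4$. If $\delta$ is small, the point $x_1$ of the slice on the spine of $Y_p$ has $\rho(x_1)\le r_1/L_1$, where $r_1$ now denotes the first of these radii.

Suppose $x_m$ lies in the slice and $\rho(x_m)\le r_m/L_1$. Suppose also that $r_m\ge L\varepsilon$, with $L$ large and $\delta$ small in terms of $L_1$. Then (i) and Lemma 4.3 give a point $x_{m+1}$ of the slice with $|x_{m+1}-x_m|\le Cr_m/L_1$ and $\rho(x_{m+1})\le r_{m+1}/L_1$. Stop when $r_m<L\varepsilon$, or pass to the limit if $\varepsilon=0$. ∎

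**Corollary 4.6.** *Estimate (3.1) holds with $\kappa_*=2$. If $\varepsilon=0$, the sets $T_J$ are disjoint $C^1$ manifolds, relatively open in $T$, and $\mathcal H^{N-2}(T\cap[0,1]^N)<\infty$.*

*Proof.* Repeat the proof of Lemma 3.1 with $\kappa_*=2$. This time cover only $T\setminus\bigcup T_J$ by small balls, which Lemma 2.5 allows.

At a point of $T_J$ the limit $w$ has small excess at some scale $r_0$. By (3.3) with $\kappa_*=3/2$, so does $u_n$ for large $n$. By Proposition 4.5(ii), the slices of $\{\rho_n\le s_n\}\cap B_{r_0}$ have diameter at most $Cs_n$. So this set has measure at most $Cs_n^2r_0^{N-2}$, and it is included in the term with $C_1$.

If $\varepsilon=0$, then $T=\{\rho=0\}$, and (3.1) bounds its measure. Near a point of $T_J$, Proposition 4.5 applies for every $\kappa$ at a small enough scale. It shows that $T$ is there a Lipschitz graph with constant $C\kappa$. The rotations in (i) are summable, so each of its points $x$ has a unique blow-up $Y_{p(x)}$, and $|p(x)-p|\le\kappa$. Hence $p(\cdot)$ is continuous and $T_J$ is of class $C^1$. ∎

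With $\kappa_*=2$, (3.2) also gives, for $L\ge1$ and $\rho(x)\le r\le r_1$,
$$
\int_{B_r(x)\cap\{\rho>L\varepsilon\}}\beta\le CL^{-1/2}\varepsilon r^{N-2}. \tag{4.7}
$$

## 5. Proof of Theorem 1.3

If $u$ does not minimize $\mathcal F_0$, the first-order lower bound shows that the Γ-limit at $u$ is infinite. So we fix a minimizer $u_0$. From now on constants may depend also on $f$ and $u_0$.

### 5.1. Mass corrections and boxes

**Lemma 5.1.** *There is a unique $\lambda\in\mathbb R^M$ such that the first variation of $E_0(u)+\int f\cdot u$ at $u_0$ along each smooth vector field $V$ equals $\lambda\cdot\int u_0\operatorname{div}V$.*

*Let $\varepsilon_n\to0$, with $\varepsilon_n=0$ allowed. Let $w_n\to u_0$ in $L^1$ with $E_{\varepsilon_n}(w_n)\to E_0(u_0)$, and set $\Delta_n:=\int w_n-\mathcal M$. Then there are $\tilde w_n\to u_0$ with*
$$
\mathcal F_{\varepsilon_n}(\tilde w_n)=E_{\varepsilon_n}(w_n)+\int f\cdot w_n-\lambda\cdot\Delta_n+o(|\Delta_n|).
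$$

*Proof.* All phases are present in $u_0$, so $e\cdot u_0$ is nonconstant for every $e\ne0$. Hence there are fields $V_1,\dots,V_M$ for which the vectors $\int u_0\operatorname{div}V_l$ form a basis of $\mathbb R^M$. The existence of $\lambda$ follows from the multiplier rule.

Let $\Phi_s:=\mathrm{id}+\sum s_lV_l$. The mass and the energy of $w_n\circ\Phi_s^{-1}$ are bounded in $C^2$ as functions of $s$. The masses converge to the mass of $u_0\circ\Phi_s^{-1}$. The energies have liminf at least the energy of $u_0\circ\Phi_s^{-1}$, with convergence at $s=0$. Therefore the gradients at $s=0$ converge in both cases. The inverse function theorem gives $s_n=O(|\Delta_n|)$ restoring the mass, and Taylor's formula concludes the proof. ∎

Arguing by contradiction, it follows that for every $\gamma>0$, all partitions $v$ close enough to $u_0$ in $L^1$ satisfy
$$
\mathfrak m\le E_0(v)+\int f\cdot v-\lambda\cdot\Big(\int v-\mathcal M\Big)+\gamma\Big|\int v-\mathcal M\Big|. \tag{5.1}
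$$
In particular, there is $\Lambda_1\ge 4$ such that $\mathfrak m\le E_0(v)+\int f\cdot v+\Lambda_1\|v-u_0\|_{L^1}$ for all partitions $v$. So $u_0$ is a $(0,\Lambda)$-minimizer for some $\Lambda$. Lemma 2.5 and Corollary 4.6 prove Theorem 1.3(i), except for the finiteness of $\tau_J$.

**Lemma 5.2.** *Let $u_\varepsilon\to u_0$ be periodic $(\varepsilon,\Lambda)$-minimizers, or let $u_\varepsilon\equiv u_0$. Fix small $\gamma,\theta>0$ and $L\ge1$. For $K$ large and then $\varepsilon$ small, set $r:=K\varepsilon$. There are disjoint boxes $Q^m=x_m+rO_mQ_1$, with $O_m$ orthogonal, and calibrations $p^m$ of types $J_m$ adapted to them, such that the following hold.*

*(a) $\rho(x_m)\le C_\gamma\varepsilon$ and $e_{p^m}(x_m,3Nr)\le C/K$. If $u_\varepsilon\equiv u_0$, then $\rho(x_m)=0$, and the excess tends to zero with $\varepsilon$, uniformly in $m$.*

*(b) For each $J$, $\ \big|\sum_{J_m=J}(2r)^{N-2}-\mathcal H^{N-2}(T_J)\big|\le C\gamma$.*

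*(c) The prisms $\Pi^m:=x_m+rO_m\Pi_{\theta,\gamma}$ satisfy $|\{\rho\le L\varepsilon\}\setminus\bigcup\Pi^m|\le C\gamma L^2\varepsilon^2$. Moreover, the sections of $\{\rho\le L\varepsilon\}\cap Q^m$ orthogonal to the spine have diameter at most $CL\varepsilon$.*

*Proof.* By Corollary 4.6 and Vitali's covering theorem, we can cover $T$, up to $\mathcal H^{N-2}$-measure $\gamma$, by finitely many disjoint small boxes. We choose them so that, at the centre of each, $u_0$ satisfies the hypotheses of Proposition 4.5 with $\kappa=\gamma$, strictly and with $r_0$ a fixed multiple of the side. By (3.3) and the convergence of the energy measures, so does $u_\varepsilon$ for small $\varepsilon$.

Cover the rest of $T$ by finitely many balls with $\sum s_l^{N-2}\le C\gamma$. For small $\varepsilon$ the set $\{\rho\le L\varepsilon\}$ lies in these boxes and balls. By Corollary 4.6, the balls contribute at most $C\gamma L^2\varepsilon^2$ to its measure.

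In each box divide the $t$-cube into cubes of side $2r(1+C\gamma)$, discarding the incomplete ones. Over the centre of each cube pick $x_m$ by Proposition 4.5(iii), and pick $p^m$ by Proposition 4.5(i) with $\kappa_*=2$. We can take $O_m$ within $C\gamma$ of the frame of the large box, so the $Q^m$ are disjoint. This proves (a) and (b).

Proposition 4.5(ii), used with $\kappa=1/2$, bounds the diameters of the sections. Consider a point of $\{\rho\le L\varepsilon\}$ lying over one of the concentric cubes of side $2r(1-C'\gamma)$. By Proposition 4.5(ii) and Lemma 4.3, it belongs to $\Pi^m$ once $K$ is large. The remaining values of $t$ form a set of measure at most $C\gamma$, and (c) follows. ∎

### 5.2. Limsup inequality

**Proposition 5.3.** *There are $u_\varepsilon\to u_0$ with $\limsup(\mathcal F_\varepsilon(u_\varepsilon)-\mathfrak m)/\varepsilon\le\mathcal F^{(2)}(u_0)$. Here the value $\tau_J=-\infty$ is allowed.*

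*Proof.* **Step 1** (*construction*). Take open representatives $\Omega_i$ of the phases. Let $d(x)\le\hat\rho(x)$ be the second and the third smallest of the distances $\operatorname{dist}(x,\Omega_i)$, with $\hat\rho=\infty$ if $k=2$. Then $\hat\rho\ge\rho$.

Let $\chi$ be a smooth cutoff with $\chi=0$ on $(-\infty,1/2]$ and $\chi=1$ on $[1,\infty]$. If $x\in\Omega_i$ and $\Omega_j$ is the nearest other phase, set
$$
w(x):=z_1+\chi\Big(\frac{\hat\rho}\varepsilon-2\Big)\Big[z_i-z_1+\chi\Big(\frac{\hat\rho-d}\varepsilon\Big)\big(q_{ij}(-d/\varepsilon)-z_i\big)\Big].
$$
Since $q_{ji}(s)=q_{ij}(-s)$, the map $w$ is Lipschitz. Where one of the two cutoffs is not $1$, its energy density is at most $C\varepsilon^{-1}e^{-c\rho/\varepsilon}$.

**Step 2** (*normal coordinates*). Outside $T$, the phases are almost minimizers of the perimeter. Their reduced boundaries are $C^2$, with bounded mean curvature $H$, and they contain every boundary point that is touched by a ball (see [Mag]).

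Where both cutoffs equal $1$, we can therefore write $x=\pi+s\nu(\pi)$, with $\pi$ a regular point of some $\Sigma_{ij}$. The Jacobian of this parametrization is $\prod(1+s\kappa_l)\le e^{sH(\pi)}$, where the $\kappa_l$ are the principal curvatures.

Let $\pi_\varepsilon$ be the image, under $(\pi,s)\mapsto\pi+s\nu(\pi)$, of the measure
$$\sum_{i<j}\frac2\varepsilon|q_{ij}'(s/\varepsilon)|^2e^{sH}\,ds\,d\mathcal H^{N-1}\llcorner\Sigma_{ij}.$$
By the normalization of $q_{ij}$, we have $\pi_\varepsilon(\Omega)=E_0(u_0)+O(\varepsilon^2)$. By the area formula,
$$
\mu_w-\pi_\varepsilon\le C\varepsilon^{-1}e^{-c\rho/\varepsilon}dx. \tag{5.2}
$$
By (3.1) we have $\int e^{-c\rho/\varepsilon}=O(\varepsilon^2)$. So dominated convergence in the same coordinates gives
$$
\varepsilon^{-1}(w-u_0)\,dx\rightharpoonup\sum_{i<j}\ell_{ij}\,\mathcal H^{N-1}\llcorner\Sigma_{ij}. \tag{5.3}
$$

**Step 3** (*junctions*). Take the boxes of Lemma 5.2 for $u_0$. By (5.2), Lemma 5.2(c) and (3.1), the measure $\mu_w-\pi_\varepsilon$ of their complement is at most $C\varepsilon(\gamma L^2+e^{-cL/2})$.

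Blow up a box at scale $\varepsilon$, with $K$ fixed. Then $u_0$ converges to $Y$ with vanishing excess. By Lemma 2.4, the rescaled functions $d$ and $\hat\rho$ converge locally uniformly. Their gradients have modulus one, so they also converge in $H^1_{loc}$.

Hence $w$ converges in $H^1_{loc}$ to the map $U^0(y)$ given by the same formula for $Y$. This is a junction profile with zero shifts. On open sets, the liminf of the rescaled $\pi_\varepsilon$ is at least $e^0\,dx$, where
$$e^0(y):=\sum_a2|q_a'(\nu_a\cdot y)|^2\,\mathbf 1_{\{n_a\cdot y>0\}} .$$
For profiles with zero shifts, $\mathcal E(U)=\int_{\mathbb R^2}(|\nabla U|^2+W(U)-e^0)$.

Given a real number $\tau_J'>\tau_J$, there is $\psi\in C_c^\infty(\mathbb R^2;\mathbb R^M)$ with $\mathcal E(U^0+\psi)<\tau_J'$. To see this, start from a nearly optimal profile. Remove its shifts linearly over a length $R$, at cost $O(1/R)$. Then cut off its exponentially small difference from $U^0$ and mollify.

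In each box add the rescaled $\psi$ to $w$, cut off in $t$ within distance $\varepsilon$ of the ends of the box. The box then contributes at most $\varepsilon(2r)^{N-2}(\tau'_{J_m}+o(1))$, as $\varepsilon\to0$ and then $K\to\infty$. The modification does not affect (5.3). By Lemma 5.2(b), the new map $w$ satisfies
$$
E_\varepsilon(w)\le E_0(u_0)+\varepsilon\Big(\sum_J\tau_J'\mathcal H^{N-2}(T_J)+\text{error}\Big),
$$
where the error is arbitrarily small if $L,\gamma,K,\varepsilon$ are chosen in this order.

**Step 4** (*bulk and mass*). Let $g\in C_c^\infty(\bigcup\Omega_i;\mathbb R^M)$. Adding $\varepsilon g$ to $w$ increases $E_\varepsilon$ by $\frac\varepsilon2\int D^2W(u_0)g\cdot g+o(\varepsilon)$. The mass defect is $O(\varepsilon)$, and we correct it with Lemma 5.1. By (5.3), the resulting maps $u_\varepsilon$ satisfy
$$
\limsup\frac{\mathcal F_\varepsilon(u_\varepsilon)-\mathfrak m}\varepsilon\le\sum_J\tau_J'\mathcal H^{N-2}(T_J)-\sum_{i<j}\int_{\Sigma_{ij}}\lambda_f\cdot\ell_{ij}+\int\Big(\frac12D^2W(u_0)g\cdot g-\lambda_f\cdot g\Big)+\text{error}.
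$$
Let $g\to D^2W(u_0)^{-1}\lambda_f$ in $L^2$ and $\tau_J'\to\tau_J$, and diagonalize. ∎

### 5.3. Liminf inequality

We first show that each prism contains the line tension. Let $\varrho$ be the inradius of $\triangle$.

**Lemma 5.4.** *Let $U_n$ be uniformly bounded $C^1$ maps on $R_n\triangle$, with $R_n\to\infty$. Suppose that the values of $U_n$ at the vertices converge to the corresponding wells, and that its one-dimensional energy along each side $a$ tends to $\sigma_a$. Then*
$$
\liminf\Big[\int_{R_n\triangle}\big(|\nabla U_n|^2+W(U_n)\big)-R_n\varrho\sum_a\sigma_a\Big]\ge\tau_J .
$$

*Proof.* By Lemma 2.1(i), the trace of $U_n$ on the side $a$ is $H^1$-close to $q_a(\nu_a\cdot y-h_{a,n})$ for some $h_{a,n}$. The centre of this profile lies on the side, at a distance from its ends that tends to infinity.

Extend $U_n$ to $\mathcal C_a\setminus R_n\triangle$ by this shifted connection, cut off to the wells within unit distance of $\partial\mathcal C_a$. Correct the trace in a collar of unit width by a function whose $H^1$ norm tends to zero. The result is a junction profile. Its energy in $R\triangle\setminus R_n\triangle$ is at most $(R-R_n)\varrho\sum\sigma_a+o(1)$, uniformly in $R$.

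For every junction profile, $\mathcal E$ is also the limit of the energy in $R\triangle$ minus $R\varrho\sum\sigma_a$. The claim follows. ∎

**Lemma 5.5.** *In the first case of Lemma 5.2, fix $\delta_1>0$ and suppose that the $\tau_{J_m}$ are finite. If $K$ is large and then $\varepsilon$ is small, then for every $m$,*
$$
X_{p^m}(\Pi^m)-\int_{\Pi^m}\beta\ge\varepsilon(2r)^{N-2}(\tau_{J_m}-C\gamma).
$$
*Moreover, the event that the rescaled sample is not $\delta_1$-close to $Y$ in $L^1(Q_3)$ has probability at most $\gamma/K$.*

*Proof.* Consider a sequence of boxes with $K\to\infty$ and $r\to0$, rescaled to $Q_1$. The interface width becomes $\varepsilon=1/K$, and $u\to Y$ by Lemma 4.3. By Remark 3.3, the expected measure of $\{v\ne Y\}$ outside any fixed neighborhood of $S$ is $O(\varepsilon^{3/2})$. Markov's inequality gives the second assertion.

Let $I:=(-1+\gamma,1-\gamma)^{N-2}$, and consider the triangles $\theta'\triangle\times\{t\}$ with $(\theta',t)\in(\theta/2,\theta)\times I$. Their sides $a$ foliate a region that meets only the face $F_a$.

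Along a subsequence, for a.e. $(\theta',t)$, we have $u\to Y$ in $L^1$ on the sides, and the energy along the side $a$ has liminf at least $\sigma_a$. Since $\mu_u\rightharpoonup\mu_Y$, these energies converge to $\sigma_a$ in measure. This forces the values at the vertices to converge to the wells, too. By Lemma 5.4,
$$
\int_{\theta'\triangle\times\{t\}}\Big(\varepsilon|\nabla u|^2+\frac{W(u)}\varepsilon\Big)dy\ge\theta'\varrho\sum_a\sigma_a+\varepsilon(\tau_J-\gamma) \tag{5.4}
$$
outside a set $G$ of pairs $(\theta',t)$ whose measure tends to zero.

On the side $a$, from $p_i$ to $p_j$, we have $p_i\cdot n_a=p_j\cdot n_a=\varrho$. So, by Remark 3.3, the flux of $p(\mathbb Ev)$ through the boundary of the triangle is $\theta'\varrho\sum\sigma_a$, up to an error that is $O(\varepsilon^{3/2})$ in $L^1(d\theta'dt)$.

Thus, outside $G$, the integral of the density of $X_p-\beta\,dx$ over the triangle is at least $\varepsilon(\tau_J-\gamma)$, up to this error. On $G$ we use only $X_p\ge0$. By (3.2), (4.7) and Proposition 4.5(ii), for every $L'\ge1$,
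$$
\iint_G\int_{\theta\triangle\times\{t\}}\beta\le C\varepsilon\big(L'^2|G|+L'^{-1/2}\big).
$$
So this quantity is $o(\varepsilon)$. Finally, $X_p\ge0$, and the integral of $\beta$ over $(\theta\triangle\setminus\frac\theta2\triangle)\times I$ is $O(\varepsilon^{3/2})$. Averaging over $\theta'$ concludes the proof. ∎

**Proposition 5.6.** *The constants $\tau_J$ with $T_J\ne\emptyset$ are finite. If $w_\varepsilon\to u_0$ in $L^1$, then $\liminf(\mathcal F_\varepsilon(w_\varepsilon)-\mathfrak m)/\varepsilon\ge\mathcal F^{(2)}(u_0)$.*

*Proof.* **Step 1** (*reduction to almost minimizers*). We may assume $\mathcal F_\varepsilon(w_\varepsilon)\le\mathfrak m+C\varepsilon$. Fix $\Lambda_2>\Lambda_1+|\lambda|+1$, and let $u=u_\varepsilon$ minimize
$$
E_\varepsilon(u)+\int f\cdot u+\Lambda_2\Big|\int u-\mathcal M\Big|+\Lambda_2\big(\|u-u_0\|_{L^1}-\|w_\varepsilon-u_0\|_{L^1}\big)_+ .
$$
By (H.2), projecting onto $\overline B_{R_0}$ decreases this functional for small $\varepsilon$. So $|u|\le R_0$, and $u$ is an $(\varepsilon,\Lambda)$-minimizer with $\Lambda$ fixed.

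Since $\Lambda_2>\Lambda_1$, the first-order limit gives $u_\varepsilon\to u_0$ and $\mu_{u_\varepsilon}\rightharpoonup\mu_{u_0}$. Moreover,
$$
\mathcal F_\varepsilon(w_\varepsilon)\ge E_\varepsilon(u)+\int f\cdot u-\lambda\cdot\Big(\int u-\mathcal M\Big)+\Big|\int u-\mathcal M\Big|. \tag{5.5}
$$
Let $v$, $\beta$ and $\mathcal B$ be as in Proposition 3.2.

**Step 2** (*two negligible sets*). Let $D:=\operatorname{dist}(u,Z)$. On $\mathcal B$ we have $D\le C\varepsilon^{3/4}$, and outside $\mathcal B$ we have $D\ge c\varepsilon^{3/4}$.

Fix a small $\delta>0$. Near each well $z_i$, test (2.1) with $g(D)(u-z_i)/D$. Here $g$ rises from $0$ to $1$ on $[c\varepsilon^{3/4}/2,c\varepsilon^{3/4}]$, equals $1$ up to $2\delta$, and decreases linearly to $0$ at $4\delta$. On the support of $g$ we have $\nabla W(u)\cdot(u-z_i)/(\varepsilon D)\ge cD/\varepsilon\gg\Lambda$. The gradient term has the favorable sign wherever $g'\ge0$. With Lemma 2.1(ii) we get
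$$
\limsup\frac1\varepsilon\int_{\mathcal B^c\cap\{D\le2\delta\}}D\le\frac C\delta\limsup\mu_u(\{2\delta\le D\le4\delta\})\le C\delta. \tag{5.6}
$$
In particular $\int_{\mathcal B^c}D\le C\varepsilon$, and $|\mathcal B^c|\to0$.

Let $\mathcal S$ be the set of points, in some $2B_\alpha$, at which $u$ is $\delta_0$-close to a well outside the label $J_\alpha$. We claim that $|\mathcal S|=o(\varepsilon)$. By cleanliness and (3.1), the balls with $\rho_\alpha\le s$ contribute at most $C\varepsilon\sum\rho_\alpha^{N-1}\le C\varepsilon s$. The other balls are bounded in number. Along a subsequence they converge to balls in which $u_0$ takes only the values of the label. By (2.2), Lemma 2.1(ii) and the choice of $\delta_0$, they contribute $o(\varepsilon)$. This proves the claim.

On $\mathcal B\setminus\mathcal S$, every sample $v$ equals the well nearest to $u$. Hence $v\to u_0$ in $L^1$, uniformly over the samples.

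**Step 3** (*surface and bulk terms*). Fix $L$ and $\gamma$. Take $\theta$ and $\delta_1$ from Lemma 4.2, and the boxes from Lemma 5.2. Their total volume is $O(K^2\varepsilon^2)$. Let $\Pi:=\bigcup\Pi^m$ and
$$
\mathcal R:=\int\lambda_f\cdot(u-\mathbb Ev)+\gamma\,\mathbb E\int|u-v|-\mu_u(\mathcal B\setminus\Pi).
$$
We claim that
$$
\limsup\frac{\mathcal R}\varepsilon\le\sum_{i<j}\int_{\Sigma_{ij}}\lambda_f\cdot\ell_{ij}+\frac12\int\lambda_f\cdot D^2W(u_0)^{-1}\lambda_f+C\gamma. \tag{5.7}
$$

The sets $\mathcal S$ and $\mathcal B\cap\Pi$ contribute $o(\varepsilon)$. On the rest of $\mathcal B$, write $u=z_i+\zeta$ with $|\zeta|\le C\varepsilon^{3/4}$. There the integrand is at most
$$
\lambda_f\cdot\zeta+\gamma|\zeta|-W(z_i+\zeta)/\varepsilon\le\varepsilon\big(\tfrac12\lambda_f\cdot D^2W(z_i)^{-1}\lambda_f+C\gamma+o(1)\big).
$$
This gives the bulk term.

Outside $\mathcal S$ we have $\mathbb E|u-v|\le CD$. So on $\mathcal B^c$ the term with $\gamma$ is at most $C\gamma\varepsilon$. Let $\chi_\delta$ be a cutoff on $\mathbb R^M$ that vanishes within distance $\delta$ of $Z$ and equals $1$ beyond distance $2\delta$. By (5.6), inserting the factor $\chi_\delta(u)$ in the remaining integral over $\mathcal B^c$ changes it by at most $C\delta\varepsilon+o(\varepsilon)$.

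The measures $\varepsilon^{-1}\chi_\delta(u)(u-\mathbb Ev)\,dx$ are dominated by $C_\delta\mu_u$, so their limit does not charge $T$ or the interior of the phases. Near a point of an $ij$-interface outside $T$, Remark 3.3 gives $\mathbb Ev=z_i+(z_j-z_i)\psi_{\{i,j\}}(u)$. By Lemma 2.1(ii), the limit has density
$$
\int_{\mathbb R}\chi_\delta(q_{ij})\Big(q_{ij}-z_i-(z_j-z_i)\frac{d_W(z_i,q_{ij})}{\sigma_{ij}}\Big)ds
$$
on $\Sigma_{ij}$. The normalization of $q_{ij}$ means that $d_W(z_i,q_{ij})/\sigma_{ij}-\mathbf 1_{\{s>0\}}$ has zero integral. So this density tends to $\ell_{ij}$ as $\delta\to0$, and (5.7) follows.

**Step 4** (*finiteness*). Apply (5.1) to each sample, take expectations, and use (3.2), (5.5) and (5.7). Since $\int_\Omega\beta\le C\varepsilon$, we get $\mathcal F_\varepsilon(w_\varepsilon)\ge\mathfrak m-C\varepsilon$. Applied to the recovery sequence of Proposition 5.3, this shows that $\tau_J>-\infty$ whenever $T_J\ne\emptyset$.

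**Step 5** (*conclusion*). Modify each sample $v$ in each box. If the rescaled sample is $\delta_1$-close to $Y$, use Lemma 4.2. Otherwise replace it by $Y$ in the box. In that case the inequality of Lemma 4.2 holds with an additional term $Cr^{N-1}$, because the flux and the new interfaces are both of that order.

The modified partitions differ from $v$ on a volume $O(K^2\varepsilon^2)$, so they satisfy (5.1). We take the expectation of the resulting inequalities. By Lemma 5.2(a), (b) and Lemma 5.5, the terms $\gamma\operatorname{Exc}(v)(x_m+rO_mQ_3)$ and the additional terms add up, in expectation, to at most $C\gamma\varepsilon$.

By (3.2) and (3.4),
$$
\mathbb EE_0(v)-\sum_m\mathbb E\operatorname{Exc}_{p^m}(v)(\Pi^m)\le E_\varepsilon(u)-\mu_u(\mathcal B\setminus\Pi)+\int_{\Omega\setminus\Pi}\beta-\sum_m\Big(X_{p^m}(\Pi^m)-\int_{\Pi^m}\beta\Big).
$$
By Lemma 5.2(c), the bound $\beta\le C/\varepsilon$, and (4.7),
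$$\int_{\Omega\setminus\Pi}\beta\le C\varepsilon(\gamma L^2+L^{-1/2})+o(\varepsilon).$$
By Lemma 5.5 and Lemma 5.2(b), the last sum is at least $\varepsilon\big(\sum_J\tau_J\mathcal H^{N-2}(T_J)-C\gamma\big)$. Together with (5.5), this yields
$$
\mathfrak m\le\mathcal F_\varepsilon(w_\varepsilon)+\mathcal R-\varepsilon\sum_J\tau_J\mathcal H^{N-2}(T_J)+C\varepsilon(\gamma L^2+L^{-1/2})+o(\varepsilon).
$$
Divide by $\varepsilon$ and use (5.7). Letting $\varepsilon\to0$, then $\gamma\to0$, and then $L\to\infty$ completes the proof. ∎

Propositions 5.3 and 5.6 complete the proof of Theorem 1.3.

## References

[AB] G. Anzellotti, S. Baldo, *Asymptotic development by Γ-convergence*, Appl. Math. Optim. 27 (1993).

[ABG] S. Alama, L. Bronsard, C. Gui, *Stationary layered solutions in $\mathbb R^2$ for an Allen–Cahn system with multiple well potential*, Calc. Var. PDE 5 (1997).

[ABS] G. Alberti, G. Bouchitté, P. Seppecher, *Phase transition with the line-tension effect*, Arch. Ration. Mech. Anal. 144 (1998).

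[AFG] N. D. Alikakos, G. Fusco, Z. Geng, *On the planar four-junction solution to a vector-valued Allen–Cahn system*, arXiv:2611.20042.

[AG] N. D. Alikakos, Z. Geng, *On the triple junction problem on the plane without symmetry hypotheses*, arXiv:2210.17134.

[Amb] L. Ambrosio, *Metric space valued functions of bounded variation*, Ann. Sc. Norm. Super. Pisa 17 (1990).

[Bal] S. Baldo, *Minimal interface criterion for phase transitions in mixtures of Cahn–Hilliard fluids*, Ann. Inst. H. Poincaré Anal. Non Linéaire 7 (1990).

[CDP] R. Cristoferi, J. Deutsch, L. Pignatelli, *Low regularity potentials in heterogeneous Cahn–Hilliard functionals*, arXiv:2603.25369.

[CES] M. Colombo, N. Edelen, L. Spolaor, *The singular set of minimal surfaces near polyhedral cones*, arXiv:1709.09957.

[CG] R. Cristoferi, G. Gravina, *Sharp interface limit of a multi-phase transitions model under nonisothermal conditions*, arXiv:2001.06852.

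[CKR] G. Călinescu, H. Karloff, Y. Rabani, *An improved approximation algorithm for multiway cut*, J. Comput. System Sci. 60 (2000).

[CL] M. Cicalese, G. P. Leonardi, *A selection principle for the sharp quantitative isoperimetric inequality*, Arch. Ration. Mech. Anal. 206 (2012).

[DFL] G. Dal Maso, I. Fonseca, G. Leoni, *Second order asymptotic development for the anisotropic Cahn–Hilliard functional*, Calc. Var. PDE 54 (2015).

[FHLS] J. Fischer, S. Hensel, T. Laux, T. Simon, *The local structure of the energy landscape in multiphase mean curvature flow: weak-strong uniqueness and stability of evolutions*, arXiv:2003.05478.

[FT] I. Fonseca, L. Tartar, *The gradient theory of phase transitions for systems with two potential wells*, Proc. Roy. Soc. Edinburgh A 111 (1989).

[HS] R. Hardt, L. Simon, *Nodal sets for solutions of elliptic equations*, J. Differential Geom. 30 (1989).

[Leo] G. P. Leonardi, *Infiltrations in immiscible fluids systems*, Proc. Roy. Soc. Edinburgh A 131 (2001).

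[LM] G. Leoni, R. Murray, *Second-order Γ-limit for the Cahn–Hilliard functional*, Arch. Ration. Mech. Anal. 219 (2016).

[LMo] G. Lawlor, F. Morgan, *Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms*, Pacific J. Math. 166 (1994).

[Mag] F. Maggi, *Sets of Finite Perimeter and Geometric Variational Problems*, Cambridge Univ. Press, 2012.

[Mod] L. Modica, *The gradient theory of phase transitions and the minimal interface criterion*, Arch. Ration. Mech. Anal. 98 (1987).

[RW] J. S. Rowlinson, B. Widom, *Molecular Theory of Capillarity*, Clarendon Press, 1982.

[Sim] L. Simon, *Cylindrical tangent cones and the singular set of minimal submanifolds*, J. Differential Geom. 38 (1993).

[SS] É. Sandier, P. Sternberg, *Allen–Cahn solutions with triple junction structure at infinity*, arXiv:2305.13474.

[Ste] P. Sternberg, *The effect of a singular perturbation on nonconvex variational problems*, Arch. Ration. Mech. Anal. 101 (1988).

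[Tay] J. E. Taylor, *The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces*, Ann. of Math. 103 (1976).

[W1] B. White, *Regularity of the singular sets in immiscible fluid interfaces and solutions to other Plateau-type problems*, Miniconference on Geometry and Partial Differential Equations (Canberra, 1985), 1986.

[W2] B. White, *Existence of least-energy configurations of immiscible fluids*, J. Geom. Anal. 6 (1996).

[W3] B. White, *Stratification of minimal surfaces, mean curvature flows, and harmonic maps*, J. Reine Angew. Math. 488 (1997).

[ZS] A. Zuniga, P. Sternberg, *On the heteroclinic connection problem for multi-well gradient systems*, J. Differential Equations 261 (2016).
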